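\documentclass[12pt]{amsproc}
\usepackage{amsfonts,amssymb}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\sm{\setminus}
\def\ovl{\overline}
\def\Rays{\mathcal{R}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\modul}{mod}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Dynamic Rays Beyond Bounded Type]{Dynamic Rays Beyond Bounded Type:
Random Entire Functions, Exponential Sums, and the Dimension Paradox}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eremenko conjectured that all components of the escaping set of an entire
function are unbounded and, more strongly, that every escaping point can be
joined to $\infty$ by a curve of escaping points. Both statements fail in
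general, and the known theorems that produce such curves rest on a bounded
set of singular values.

We prove three results without that assumption. (1) For every $\rho>0$, the
Gaussian entire function of order $\rho$ almost surely satisfies the strong
form of the conjecture. (2) Every exponential sum $\sum a_je^{b_jz}$
satisfies the conjecture, and almost every one satisfies its strong form.
(3) For most large multiples of sums such as $\cos z+\cosh z$, the Julia set
is $\C$, all rays land, every point is on a ray or is a landing point, and
the union of the rays has Hausdorff dimension $1$.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about a polynomial Julia set is learned from outside,
along the rays which foliate the basin of $\infty$. For a transcendental
entire function $f$, the substitute for this basin is the escaping set
$I(f)=\{z\colon f^k(z)\to\infty\}$. Fatou \cite{Fatou} noticed that for
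certain explicit maps this set contains curves to $\infty$, and he asked
whether the same happens for much more general functions. Eremenko
\cite{Eremenko} conjectured that every component of $I(f)$ is unbounded. The
\emph{strong form} of his conjecture says that every escaping point can be
joined to $\infty$ by a curve in $I(f)$.

The strong form was proved for exponential maps in \cite{SZ} and for cosine
maps $ae^z+be^{-z}$ in \cite{RoS}. For cosine maps with strictly preperiodic
critical orbits, Schleicher \cite{Schleicher} went on to describe the whole
plane: every ray lands, and every point is on a ray or is a landing point.
Since the rays together have dimension $1$, this gave the extreme planar case
of the dimension paradox discovered by Karpi\'nska \cite{Karpinska}.

These results have since been extended within the class $\mathcal B$ of
functions of \emph{bounded type}, those whose critical and asymptotic values
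form a bounded set. Rottenfu{\ss}er, R\"uckert, Rempe and Schleicher
\cite{RRRS} proved the strong form for compositions of finite order maps in
$\mathcal B$ (see also \cite{Baranski}), and disproved it for $\mathcal B$ as
a whole. Landing theorems for all rays of large subclasses of $\mathcal B$
are due to Mihaljevi\'c-Brandt \cite{MB}, to Alhamed, Rempe and Sixsmith
\cite{ARS}, and to Pardo-Sim\'on \cite{PS}. All this work uses the fact that
$f$ is a covering over a neighborhood of $\infty$. Outside $\mathcal B$, even
the weak form of the conjecture can fail, by a theorem of Mart\'i-Pete, Rempe
and Waterman \cite{MRW}.

Bounded type is, however, a very special property. A random Taylor series
does not have it, and neither does $\cos z+\cosh z$. For such functions the
main positive tool has been the theory of spiders' webs of Rippon and
Stallard \cite{RS}. It shows in many cases that $I(f)$ is connected, but it
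gives no curves. Sixsmith \cite{Sixsmith} applied it to exponential sums
whose frequencies are the roots of unity, and Dourekas \cite{Dourekas} found
some curves in the Julia sets of such sums. We refer to \cite{BR} for a
survey. The question behind this paper is whether the counterexamples or the
cosine maps are the better guide to ordinary entire functions. Our three
results all favor the cosine maps.

The first result concerns typical functions. Let $\rho>0$, let $\xi_n$ be
independent standard complex Gaussian variables, and put
\begin{equation}\label{EqGauss}
F_\rho(z):=\sum_{n\ge0}\xi_n\frac{z^n}{(n!)^{1/\rho}}\,.
\end{equation}
This function has order $\rho$, and $F_2$ is the usual Gaussian entire
function. We prove that \emph{almost surely, every escaping point of $F_\rho$
is joined to $\infty$ by a curve on which the iterates tend to $\infty$
uniformly} (Theorem~\ref{ThmGauss}).

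The second result concerns \emph{exponential sums}, the non-constant
functions $\sum_{j=1}^na_je^{b_jz}$ with $a_j\ne0$ and distinct frequencies
$b_j\in\C$. We prove that \emph{Eremenko's conjecture holds for every
exponential sum}, and for all finite compositions of such sums with each other
and with polynomials. If no three frequencies are collinear, then \emph{the
strong form holds for almost every multiple of the sum}
(Theorem~\ref{ThmSums}).

The third result takes Schleicher's description of the plane out of the class
$\mathcal B$. Let $g$ be an exponential sum with simple zeros whose
frequencies lie on the unit circle and contain $0$ in the interior of their
convex hull. Then for most large $\lambda$, \emph{the Julia set of
$\lambda g$ is $\C$, every ray lands, every point is on a ray or is a landing
point, and the rays together have dimension $1$} (Theorems~\ref{ThmLanding}
and~\ref{ThmDimension}). These maps have infinitely many critical orbits. We
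know of no earlier entire function with unbounded singular set for which
such a description has been given.

Instead of inverse branches, which need not exist here, we use a class of
curves that is preserved under lifting, whichever way the lift turns at a
critical point. Repeated lifts of such curves converge as soon as pull-backs
of disks shrink, and we show that they do shrink for almost all parameters.
Several ingredients are borrowed. The nested annuli are in the style of
Branner and Hubbard \cite{BH}, and the compactness criterion for curves is
that of Aizenman and Burchard \cite{AB}. The measure estimate is a parameter
version of McMullen's argument in \cite{McMullen}. The idea of a head start
along a ray is from \cite{Schleicher,RRRS}, and the final covering argument is
Karpi\'nska's.

\section{Notation and Background}

A \emph{curve} is a continuous map defined on a compact interval or on an
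interval $[0,T)$. We write $x_k:=f^k(x)$ for the orbit of $x$, and
$B(w):=D(w,|w|/2)$. A branch of the logarithm maps $B(w)$ to a set of diameter
less than $2$. The letters $c$ and $C$ denote positive constants which may
change from line to line.

We use the following standard fact on lifting \cite[Section~II.3]{Rickman}.
If $f$ is entire and non-constant, $\beta\colon[0,\infty)\to\C$ tends to
$\infty$, and $f(x)=\beta(0)$, then there is a curve
$\gamma\colon[0,T)\to\C$, with $T\le\infty$, which starts at $x$, tends to
$\infty$, and satisfies $f\circ\gamma=\beta$ on $[0,T)$. We call $\gamma$ a
\emph{lift} of $\beta$ and reparametrize it by $[0,\infty)$ when convenient.

We also use a standard inequality for annuli. Let $F\colon P\to B$ be a proper
holomorphic map of degree $d$ between bounded simply connected domains, let
$\Delta\subset B$ be a closed disk, and let $\Delta'$ be a component of
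$F^{-1}(\Delta)$. Pulling back the extremal metric gives
\begin{equation}\label{EqModulus}
\modul(P\sm\Delta')\ge\modul(B\sm\Delta)/d\,.
\end{equation}

\begin{lemma}[Compactness of Curves \cite{AB}]\label{LemCompact}
Let $\Gamma_n\colon[0,1]\to\ovl\C$ be curves. Suppose that for every $\eps>0$
there is an $N$ such that each $\Gamma_n$ can be cut into at most $N$ arcs of
spherical diameter at most $\eps$. Then after increasing reparametrizations,
a subsequence converges uniformly.
\end{lemma}

\begin{proof}
Fix $n$. For each $j\ge1$, cut $[0,1]$ into exactly $N_j$ intervals on which
$\Gamma_n$ has diameter at most $2^{-j}$, with $N_j$ independent of $n$.
Spread the mass $2^{-j}/N_j$ uniformly on each interval, sum over $j$, and
parametrize $\Gamma_n$ by the resulting measure. An interval of new length
less than $2^{-j}/N_j$ is covered by two intervals of level $j$. Hence the
reparametrized curves are equicontinuous.
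\end{proof}

Call a curve $\gamma$ in $\C\sm\{0\}$ \emph{$K$-radial} if a continuous
branch $\log\gamma=u+iv$ satisfies
\[
u(s')\ge u(s)-K\quad\text{and}\quad|v(s')-v(s)|\le K
\qquad\text{for all }s\le s'.
\]
Given $f$, let $\Phi(w):=\log f(e^w)$. Call $z=e^w$ \emph{regular} if
$a:=|\Phi'(w)|\ge100$ and $\Phi$ is holomorphic on $D(w,10/a)$ with
$|\Phi'/\Phi'(w)-1|\le1/10$ there. The functions $f$ and $\lambda f$ have the
same regular points. On the circle of radius $5/a$ around $w$ we have
$|\Phi-\Phi(w)|>2$. Therefore:
\begin{equation}\label{EqRegular}
\parbox{0.8\textwidth}{\emph{a component of $f^{-1}(B(w'))$ which contains a
regular point contains no critical point.}}
\end{equation}

We work with three properties of a transcendental entire function $f$.
\begin{itemize}
\item[(A)] There is a $K_0$ such that for every $K$ there is an $R$ with the
following property: if $f\circ\gamma$ is $K$-radial and $|f\circ\gamma|\ge R$,
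then $\gamma$ is $K_0$-radial.
\item[(B)] There is an $\eps\in(0,1)$ such that for every $K$ there is an $R$
with the following property: if $\log(f\circ\gamma)$ has diameter at most $K$
and $|f\circ\gamma|\ge R$, then $\diam\gamma\le|\gamma(0)|^{1-\eps}$.
Moreover, for large $|w|$, a component of $f^{-1}(B(w))$ which contains a
point $z$ contains at most $C\log|z|$ critical points.
\item[(C)] There is an $R$ with the following property: if $\zeta$ is a
critical point, $k\ge1$, and $|f^l(\zeta)|\ge R$ for $1\le l\le k$, then
$|f^k(\zeta)|\ge|\zeta|$, and $f^l(\zeta)$ is regular for $1\le l<k$.
\end{itemize}
Each property persists when $R$ is increased. Note that $|f(z)|\ge R$ forces
$|z|$ to be large when $R$ is large. Properties (A) and (B) describe the
geometry of $f$ and pass to all multiples $\lambda f$, $\lambda\neq0$. Only
(C) involves iteration.

\section{Joining Escaping Points to Infinity}

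\begin{theorem}[Unbounded Components]\label{ThmWeak}
If $f$ satisfies {\rm(A)}, then every $x\in I(f)$ lies in an unbounded closed
connected set on which $f^k\to\infty$ uniformly.
\end{theorem}

\begin{proof}
Apply (A) with $K=K_0$, and assume first that $|x_k|\ge e^{K_0}R$ for all $k$.
Fix $n$. Take the radial ray from $x_n$ to $\infty$, and lift it successively
to curves starting at $x_{n-1},\dots,x_0$. A $K_0$-radial curve starting at
$x_k$ has modulus at least $R$, so by (A) all these lifts are $K_0$-radial.
The last one is a curve $\beta^n$ from $x$ to $\infty$ such that
\begin{equation}\label{EqBeta}
f^k\circ\beta^n\text{ is $K_0$-radial and }
|f^k\circ\beta^n|\ge e^{-K_0}|x_k|\qquad(0\le k\le n).
\end{equation}
Let $X$ be the closed set on which $|f^k|\ge e^{-K_0}|x_k|$ for all $k$. Stop
each $\beta^n$ when it first reaches the circle $|z|=M$. A Hausdorff limit of
these arcs is a continuum in $X$ which joins $x$ to that circle. As $M$ is
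arbitrary, the component of $X$ containing $x$ is unbounded.

In general, this gives a suitable set $Y$ for some $x_m$. Let $Z$ be the
component of $f^{-m}(Y)$ containing $x$. If $Z$ were bounded, it would have a
bounded open neighborhood $U$ whose boundary avoids $f^{-m}(Y)$. Then
$f^m(U)\cap Y=f^m(\ovl U)\cap Y$ would be non-empty, bounded, and both open and
closed in $Y$, which is impossible.
\end{proof}

\begin{lemma}[Shrinking]\label{LemShrink}
Suppose that $f$ satisfies {\rm(B)} and {\rm(C)}. There are $R$, $C$ and
$\theta<1$ such that if $|x_j|\ge R$ for $0\le j\le m$, then the component of
$f^{-m}(B(x_m))$ containing $x_0$ has diameter at most $C\theta^m|x_0|$.
\end{lemma}

\begin{proof}
For $j\le k\le m$, let $P_j^k$ be the component of $f^{-(k-j)}(B(x_k))$
containing $x_j$. By (B),
\[
P_j^{j+1}\subset\Delta_j:=\ovl D(x_j,|x_j|^{1-\eps})\subset B(x_j)\,.
\]
Hence $P_j^{k+1}\subset P_j^k$. These domains are bounded and simply
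connected, and the maps $f\colon P_j^k\to P_{j+1}^k$ are proper.

We claim that $f^k\colon P_0^k\to B(x_k)$ has degree at most $C\log|x_k|$. Let
$j<k$ be the first index, if any, for which $P_j^k$ contains a critical point
$\zeta$. For $1\le l\le k-j$, the point $f^l(\zeta)$ lies in
$P_{j+l}^k\subset B(x_{j+l})$, so it has modulus at least $R/2$. By (C) and
(\ref{EqRegular}), the domains $P_i^k\subset P_i^{i+1}$ with $j<i<k$ contain no
critical points. Moreover $|\zeta|\le|f^{k-j}(\zeta)|\le2|x_k|$. The claim now
follows from the second part of (B) and the Riemann--Hurwitz formula.

The annulus $B(x_k)\sm\Delta_k$ has modulus at least $c\log|x_k|$. By
(\ref{EqModulus}), for each $k<m$ there is an annulus in $P_0^k$ which
surrounds $P_0^{k+1}$ and whose modulus is bounded below by a positive
constant. By the Gr\"otzsch inequality, $P_0^m$ is surrounded within $B(x_0)$
by an annulus of modulus at least $cm$. This proves the lemma.
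\end{proof}

\begin{theorem}[Curves of Escaping Points]\label{ThmStrong}
If $f$ satisfies {\rm(A)}, {\rm(B)} and {\rm(C)}, then every $x\in I(f)$ is
joined to $\infty$ by a curve on which $f^k\to\infty$ uniformly.
\end{theorem}

\begin{proof}
It suffices to find the curve for some $x_m$ and to lift it under $f^m$. So we
may assume that $|x_k|\ge e^{K_0}R$ for all $k$, with $R$ as large as we like.
We apply Lemma~\ref{LemCompact} to the curves $\beta^n$ of (\ref{EqBeta}),
completed by their endpoint $\infty$.

Fix $M>|x|$ and $m$, let $n>m$, and let $\alpha$ be the part of $\beta^n$
before it first reaches modulus $M$. The remainder stays in
$|z|\ge e^{-K_0}M$, so its spherical diameter is small if $M$ is large. The
curve $f^{m+1}\circ\alpha$ is $K_0$-radial, and its modulus is bounded in terms
of $M$ and $m$. Cut it whenever its logarithmic modulus first reaches a new
multiple of $K_0$. This gives at most $N(M,m)$ arcs, whose logarithms have
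diameter at most $3K_0$. By (B), each corresponding arc of $f^m\circ\alpha$
lies in $B(z)$, where $z$ is its initial point. By Lemma~\ref{LemShrink}, each
corresponding arc of $\alpha$ has diameter at most $C\theta^mM$.

Choosing first $M$ and then $m$ verifies the hypothesis of
Lemma~\ref{LemCompact}; the finitely many curves with $n\le m$ do no harm. Stop
a limit curve when it first reaches $\infty$. By (\ref{EqBeta}), we have
$|f^k|\ge e^{-K_0}|x_k|$ on it for every $k$.
\end{proof}

It remains to see that (C) is typical. We consider the family $f_t:=e^tg$,
where $t$ ranges over $T=\C$ or over $T=i\R$, with area or length as the
measure.

\begin{lemma}[Almost Every Multiple]\label{LemTypical}
Let $g$ be a transcendental entire function of finite order. Suppose that
there are $\eta>0$, $R_0>0$ and a Borel set $E\subset\C$ as follows.
\begin{enumerate}
\item Every sufficiently large $z\notin E$ with $|g(z)|>R_0$ is regular and
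satisfies $|g(z)|\ge|z|^2$.
\item Let $t_0\in T$, and let $\psi$ be holomorphic on
$D=D(t_0,1/|\psi'(t_0)|)$ with $|\psi'/\psi'(t_0)-1|\le1/4$. Then the
proportion of $t\in T\cap D$ with $e^{\psi(t)}\in E$ is at most
$C|e^{\psi(t_0)}|^{-\eta}$.
\item Every critical point $\zeta$ with $|g(\zeta)|>R_0$ satisfies
$|g(\zeta)|\ge\exp(|\zeta|^\eta)$.
\end{enumerate}
Then $f_t$ satisfies {\rm(C)} for almost every $t\in T$.
\end{lemma}

\begin{proof}
Fix $t_*\in T$ and a critical point $\zeta$ for which $|e^{t_*}g(\zeta)|$ is
large, and put $z_n(t):=f_t^{n+1}(\zeta)$. Say that $t$ \emph{fails for
$\zeta$ at step $n$} if $z_n(t)\in E$, while $z_l(t)\notin E$ and
$|g(z_l(t))|>R_0$ for all $l<n$. We will show that
\begin{equation}\label{EqFail}
\operatorname{meas}\{t\in T\cap D(t_*,1)\colon t\text{ fails for }\zeta
\text{ at some step}\}\le C|e^{t_*}g(\zeta)|^{-\eta}.
\end{equation}
The constants here are uniform as long as $\Re t_*$ is bounded below.

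Let $t_0$ fail at step $n$. By (1), the points $z_l(t_0)$ with $l<n$ are
regular, and $|z_n(t_0)|\ge2^n|z_0(t_0)|$. Write $z_l=e^{w_l}$, with
$w_0(t)=t+\log g(\zeta)$ and $w_{l+1}=t+\Phi(w_l)$, where $\Phi$ is formed from
$g$. Then $w_0'=1$ and $w_{l+1}'=1+\Phi'(w_l)w_l'$. We claim that for $l\le n$,
the function $w_l$ is holomorphic on $D_l:=D(t_0,1/|w_l'(t_0)|)$ and satisfies
$|w_l'/w_l'(t_0)-1|\le1/4$ there.

Assume this for some $l<n$, and put $a:=|\Phi'(w_l(t_0))|\ge100$. Then
$|w_{l+1}'(t_0)|\ge0.99\,a\,|w_l'(t_0)|$. Hence on $D_{l+1}$ the point $w_l$
moves by at most $2/a$, so $\Phi'(w_l)$ changes by a relative amount of at most
$1/10$. By the Schwarz lemma, $w_l'$ changes there by a relative amount of at
most $1/300$. The claim for $l+1$ follows.

By (2), the parameters which fail at step $n$ occupy a proportion at most
$C(2^n|e^{t_*}g(\zeta)|)^{-\eta}$ of $T\cap D_n$. Every such parameter is the
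center of such a disk. By Vitali's covering lemma, they are covered by
a family of these disks which become disjoint when shrunk by the factor $5$.
So their measure is at most $C(2^n|e^{t_*}g(\zeta)|)^{-\eta}$. Summing over $n$
gives (\ref{EqFail}).

Since $g'$ has finite order, (3) shows that $\sum|g(\zeta)|^{-\eta}$, taken
over the critical points with $|g(\zeta)|>R_0$, converges. By the
Borel--Cantelli lemma, almost every $t$ fails for only finitely many $\zeta$.
For such a $t$, choose $R$ larger than $|e^t|R_0$ and than the moduli of these
finitely many critical values, and large enough for (1) and (3) to give
increasing moduli along the remaining critical orbits. Then (C) holds.
\end{proof}

\section{Exponential Sums}\label{SecSums}

Let $g=\sum_{j=1}^nT_j$ be an exponential sum, where $T_j(z)=a_je^{b_jz}$, and
put $h:=\max_j\log|T_j|$. The function $h$ is Lipschitz, and $|g|\le ne^h$. Fix
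a large constant $A$, and let
\[
\Omega_j:=\{z\colon\log|T_j(z)|>\log|T_k(z)|+A\text{ for all }k\ne j\},
\qquad N:=\C\sm\bigcup\nolimits_j\Omega_j\,.
\]
The sets $\Omega_j$ are open, convex and disjoint. We need four elementary
facts.

\smallskip\noindent
(E1) \emph{Every curve of diameter at least $1$ contains a point where
$\log|g|\ge h-C$. The number of critical points in a disk is bounded in terms
of its radius.} Indeed, any sequence of functions $e^{-h(z)}g(z+\cdot)$ has a
subsequence converging to a non-zero sum with the same frequencies, and such
a sum cannot vanish on a non-degenerate continuum. The same compactness,
applied to $g'$, gives the second statement.

\smallskip\noindent
(E2) \emph{If $b_j=0$, then $g$ is bounded on $\Omega_j$. Otherwise, a branch of
$\log g$ on $\ovl\Omega_j$ satisfies $|\log g-\log a_j-b_jz|\le1$ and
$|g'/g-b_j|\le|b_j|/2$.} This is how $A$ is chosen.

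\smallskip\noindent
(E3) \emph{There is a finite set of points $e_{jk}$ such that every $z\in N$ with
$h(z)$ large satisfies $z=h(z)e_{jk}+O(1)$ for one of them. In particular
$|z|\le Ch(z)$.} Indeed, for some $j\ne k$, both $\Re(b_jz)$ and $\Re(b_kz)$
equal $h(z)+O(1)$. As $h(z)$ is large and $b_j\neq b_k$, these two frequencies
are linearly independent over $\R$. Let $e_{jk}$ solve
$\Re(b_je)=\Re(b_ke)=1$.

\smallskip\noindent
(E4) \emph{If no three frequencies are collinear, then at each $z$ all but two of
the terms have modulus at most $Ce^{h(z)-c|z|}$.} Indeed, for distinct $j,k,l$,
one of $|\Re((b_j-b_k)z)|$ and $|\Re((b_j-b_l)z)|$ is at least $c|z|$.

\begin{lemma}[Lifts under Exponential Sums]\label{LemSumsA}
Every exponential sum satisfies {\rm(A)}.
\end{lemma}

\begin{proof}
Let $g\circ\gamma$ be $K$-radial, with $U:=\log|g\circ\gamma|\ge\log R$. In this
proof $C$ does not depend on $K$, and $R$ is large in terms of $K$.

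Fix $s<s'$. Let $\sigma$ be the first time in $[s,s']$ at which $\gamma$ is in
$N$, or $\sigma:=s'$ if there is none. On $[s,s']$ we have
\[
0\le U\le U(s')+K\le C|\gamma(s')|+K\,.
\]
If $\sigma>s$, then $\gamma([s,\sigma])$ lies in one set $\ovl\Omega_j$. So in
any case (E2) gives $|\gamma(\sigma)-\gamma(s)|\le C|\gamma(s')|+CK$. If
$\gamma([\sigma,s'])$ stays within distance $1$ of $\gamma(\sigma)$, then
$|\gamma(\sigma)|\le|\gamma(s')|+1$. Otherwise $\gamma(\sigma)\in N$, and (E1)
gives a $\tau\in[\sigma,s']$ with $U(\tau)\ge h(\gamma(\sigma))-C$. Then (E3)
yields $|\gamma(\sigma)|\le C|\gamma(s')|+CK$. In both cases,
$|\gamma(s)|\le C|\gamma(s')|$ when $R$ is large.

To bound the argument, let $b_1$ be a frequency of maximal modulus. Then
$\Re((b_1-b_k)\ovl b_1)>0$ for $k\ne1$, so $\Omega_1$ contains the far part of a
sector around the half-line $L:=\ovl b_1\R^+$. Suppose that $\gamma(s_0)\in L$.
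By (E2), as long as $\gamma$ remains in $\ovl\Omega_1$ after time $s_0$, it
lies in the half-strip
\[
\{z\colon|\Im(b_1(z-\gamma(s_0)))|\le K+2,\ \Re(b_1(z-\gamma(s_0)))\ge-K-2\}.
\]
For large $R$ this half-strip is contained in $\Omega_1$, so $\gamma$ never
leaves it, and $\arg\gamma$ varies by less than $1$ from then on. Before
$\gamma$ first meets $L$, its argument varies by at most $2\pi$.
\end{proof}

\begin{lemma}[Bounded Preimages]\label{LemSumsB}
For every $K$ there are $R$ and $D$ such that $\diam\gamma\le D$ whenever
$\log(g\circ\gamma)$ has diameter at most $K$ and $|g\circ\gamma|\ge R$. In
particular $g$ satisfies {\rm(B)}, and for large $|w|$ the degree of $g$ on the
components of $g^{-1}(B(w))$ is bounded by a constant $d$.
\end{lemma}

\begin{proof}
Here constants may depend on $K$. Let $t:=\log|g(\gamma(0))|$, and assume that
$\diam\gamma>2$. Every point of $\gamma$ is within distance $1$ of a point as in
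(E1), so $h=t+O(1)$ along $\gamma$. By (E3), the points of $\gamma$ in $N$ lie
within bounded distance of the finitely many points $te_{jk}$. By (E2), every
subarc which avoids $N$ has bounded diameter. So the connected set $\gamma$ is
covered by a bounded number of disks of bounded radius. The bound on the
degree follows from (E1).
\end{proof}

\begin{theorem}[Eremenko's Conjecture for Exponential Sums]\label{ThmSums}
\leavevmode
\begin{enumerate}
\item Let $f$ be an exponential sum, or any transcendental finite composition
of exponential sums and polynomials. Then every escaping point lies in an
unbounded closed connected set on which $f^k\to\infty$ uniformly.
\item If $f$ is an exponential sum and $x\in I(f)$ satisfies
$\limsup\frac1k\log\log|x_k|=\infty$, then $x$ is joined to $\infty$ by a curve
on which $f^k\to\infty$ uniformly.
\item If $g$ is an exponential sum with no three frequencies collinear, then
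for almost every $\lambda\in\C$, every escaping point of $\lambda g$ is joined
to $\infty$ by such a curve.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Near $\infty$, lifts of $K$-radial curves under a polynomial are
$(K+1)$-radial. So Lemma~\ref{LemSumsA}, applied factor by factor, shows that
$f$ satisfies (A). Apply Theorem~\ref{ThmWeak}.

(2) The proof of Theorem~\ref{ThmStrong} needs shrinking only along orbits
$(y_k)$ with $|y_k|\ge e^{-K_0}|x_k|$. For these, the map $P_0^k\to B(y_k)$ in
Lemma~\ref{LemShrink} has degree at most $d^k$. So the $k$-th annulus has
modulus at least $c\,d^{-k}\log|x_k|$. This sequence is unbounded, which gives
uniform shrinking without (C).

(3) We verify the hypotheses of Lemma~\ref{LemTypical} with $T=\C$ and
$\eta=1/2$. Let $E$ be the set of $z$ such that $|\Re(bz)|\le|z|^{1/2}$ for some
non-zero $b$ among the numbers $b_j-b_k$, $b_j$ and $ib_j$. (The numbers $ib_j$
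are included for use in Section~\ref{SecLanding}.)

If $z\notin E$ is large, then one term $T_j$ exceeds the others by a factor at
least $\exp(|z|^{1/2}-C)$, throughout any disk of fixed radius around $z$. If
$b_j=0$ or $\Re(b_jz)<0$, then $|g(z)|$ is bounded by a constant $R_0$.
Otherwise $|g(z)|\ge\exp(|z|^{1/2}-C)$, and $\Phi'=b_jz(1+o(1))$ on that disk,
so $z$ is regular. This is hypothesis (1). Near $\log z$, the set $\log E$ lies
within distance $C|z|^{-1/2}$ of boundedly many horizontal lines. This gives
hypothesis (2).

Finally let $\zeta$ be a critical point with $h(\zeta)$ large. Then $\zeta\in N$
by (E2), so $h(\zeta)\ge c|\zeta|$ by (E3). If $T_j$ and $T_k$ are the largest
and the second largest term at $\zeta$, then (E4) gives
\[
b_kg(\zeta)=b_kg(\zeta)-g'(\zeta)=(b_k-b_j)T_j(\zeta)+o(e^{h(\zeta)})\,.
\]
Thus $|g(\zeta)|\ge ce^{h(\zeta)}\ge ce^{c|\zeta|}$, and hypothesis (3) holds
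after increasing $R_0$. Now apply Theorem~\ref{ThmStrong}.
\end{proof}

The condition in (2) holds in particular on the whole fast escaping set.

\section{Random Entire Functions}

Fix $\rho>0$ and put $\phi(z):=|z|^\rho/\rho$. We say that an entire function
$f$ has \emph{even growth} if there is a $C$ such that for all large $|z|$,
\begin{equation}\label{EqEven}
|f(z)|\le|z|^Ce^{\phi(z)}\qquad\text{and}\qquad
|f(z)|+|f'(z)|\ge|z|^{-C}e^{\phi(z)}.
\end{equation}

\begin{theorem}[Functions of Even Growth]\label{ThmEven}
If $f$ has even growth, then it satisfies {\rm(A)} and {\rm(B)}, and
$e^{i\theta}f$ satisfies {\rm(C)} for almost every $\theta\in\R$.
\end{theorem}

\begin{proof}
\emph{The local model.} Let $r=|z_0|$ be large, put $\Lambda:=r^{\rho/2}$ and
$\delta:=\Lambda^{-1/2}$, and use the coordinate $z=z_0e^{u/\Lambda}$. For
$|u|\le10$ we have $\phi(z)=\phi(z_0)+\Lambda\Re u+O(1)$. By (\ref{EqEven}), the
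function $G(u):=f(z)e^{-\phi(z_0)-\Lambda u}$ satisfies $|G|\le r^C$ on this disk,
and $|G(0)|+|G'(0)|\ge r^{-C}$. Hence $|G|\ge r^{-C}$ somewhere in the unit
disk. By Jensen's formula, $G$ has at most $C\log r$ zeros $u_i$ in $|u|\le4$.
Dividing them out, and using the maximum principle and Harnack's inequality,
we obtain for $|u|\le2$
\begin{equation}\label{EqModel}
\log f=\phi(z_0)+\Lambda u+\sum\nolimits_i\log(u-u_i)+H(u),
\qquad|\Re H|+|H'|\le C\log r\,.
\end{equation}
If $u$ has distance at least $\delta$ from all $u_i$, it follows that
\begin{equation}\label{EqAway}
\frac{d\log f}{du}=\Lambda(1+o(1)),\qquad
\log|f|\ge\phi(z_0)+\Lambda\Re u-C\log^2r\,.
\end{equation}
The disks $D(u_i,2\delta)$ have total diameter $o(1)$, so every curve of
diameter at least $1/4$ contains a point outside them.

\emph{Property} (B). Let $\gamma$ start at $z_0$, and suppose that it reaches
$|u|=1$. Before reaching $|u|=1/2$, it passes through a point outside the disks
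$D(u_i,2\delta)$. By the time it has moved a distance $\delta$ from this point,
$\log f$ has changed by at least $\Lambda\delta/2$, by (\ref{EqAway}). This
exceeds any given $K$ when $r$ is large. So the curves in (B) stay in $|u|<1$
and have diameter at most $Cr^{1-\rho/2}$. Next, some circle $|u|=s$ with
$1\le s\le2$ avoids the disks $D(u_i,2\delta)$. By (\ref{EqAway}) and the
argument principle, $f$ and $f'$ have the same number of zeros inside it, and
this number is at most $C\log r$.

\emph{Property} (A). Let $f\circ\gamma$ be $K$-radial, with $K\le\log r$. Follow
$\gamma$ from $z_0=\gamma(0)$ until it first reaches $|u|=1$, or to its end.
Suppose that this arc crosses a horizontal strip of height $y$ which contains
no $u_i$. During the crossing, each $\arg(u-u_i)$ changes by at most $\pi$, so
by (\ref{EqModel}) the argument of $f$ changes by $\Lambda y+O(\log r)$ in
absolute value. Hence $y\le C\Lambda^{-1}\log r$. As there are at most $C\log r$
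points $u_i$, we get $|\Im u|\le C\Lambda^{-1}\log^2r$ on the whole arc.

So the arc can leave the unit disk only at $u=\pm1+o(1)$. It cannot leave near
$-1$. Indeed, by (\ref{EqAway}) it first passes through a point with
$|u|\le1/4$ and $\log|f|\ge\phi(z_0)-\Lambda/3$, whereas
$\log|f|\le\phi(z_0)-\Lambda/2$ near $u=-1$. Now repeat the argument from the
exit point. In each step $\log|z|$ increases by between $1/(2\Lambda)$ and
$1/\Lambda$, while $\arg z$ changes by at most $C\Lambda^{-2}\log^2r$. The total
change of argument is at most
\[
C\int_{|\gamma(0)|}^\infty r^{-\rho/2}\log^2r\,\frac{dr}r\,,
\]
which is small for large $R$. During each step, $\log\gamma$ stays within
$1/\Lambda$ of its starting value. Hence $\gamma$ is $1$-radial.

\emph{Property} (C). We apply Lemma~\ref{LemTypical} with $T=i\R$ and
$\eta=\rho/5$. Let $E$ be the set of $z_0$ for which $f$ has a zero with
$|u|\le2\delta$. If $z_0\notin E$ is large, then (\ref{EqAway}) holds for
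$|u|\le\delta$. So $\Phi'=\Lambda^2(1+o(1))$ there, $z_0$ is regular, and
$|f(z_0)|\ge|z_0|^2$. This is hypothesis (1).

For hypothesis (2), put $r:=|e^{\psi(t_0)}|$; we may assume that $r$ is large.
The curve $\psi(T\cap D)$ has bounded length, so it is covered by $C\Lambda$
disks of radius $1/\Lambda$. By the local model, its intersection with $\log E$
is covered by $C\Lambda\log r$ disks of radius $C\delta/\Lambda$. The map $\psi$
is a similarity up to a bounded bi-Lipschitz error. So the proportion in
question is at most $C\delta\log r\le Cr^{-\rho/5}$. Hypothesis (3) follows
from the second inequality in (\ref{EqEven}).
\end{proof}

\begin{theorem}[The Strong Conjecture Holds Almost Surely]\label{ThmGauss}
For every $\rho>0$, the function $F_\rho$ of {\rm(\ref{EqGauss})} almost surely
has the following property: every escaping point is joined to $\infty$ by a
curve on which the iterates tend to $\infty$ uniformly.
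\end{theorem}

\begin{proof}
We first show that $f=F_\rho$ almost surely has even growth. Put $r=|z|$,
$t=r^\rho$ and $\alpha_n:=z^n/(n!)^{1/\rho}$. Then
$|\alpha_n|=(t^n/n!)^{1/\rho}\le e^{\phi(z)}$, and these numbers decrease
geometrically for $n\ge2t$. Almost surely $|\xi_n|\le n$ for all large $n$. So
there is a deterministic $C_1$ such that almost surely, for all large $r$,
\begin{equation}\label{EqUpper}
|f(z)|+|f'(z)|+|f''(z)|\le r^{C_1}e^{\phi(z)}.
\end{equation}

Let $n=\lfloor t\rfloor$. By Stirling's formula, $|\alpha_n|$ and $|\alpha_{n+1}|$
are at least $r^{-C}e^{\phi(z)}$. Given the other coefficients, the pair
$(f(z),f'(z))$ is an affine function of $(\xi_n,\xi_{n+1})$ with determinant
$\alpha_n\alpha_{n+1}/z$. Hence for some $C_2$ and all $\tau>0$,
\[
\mathbb P\left(|f(z)|+|f'(z)|\le\tau e^{\phi(z)}\right)\le r^{C_2}\tau^4.
\]
Fix a large $L$. In each annulus $q\le|z|\le q+1$, where $q$ is a large integer,
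take a net of mesh $q^{-L}$ with at most $Cq^{2L+1}$ points. Put
$\tau=q^{C_1+1-L}$. The probability that the above event occurs at some point
of the net is at most $Cq^{C_2+4C_1+5-2L}$, which is summable. So almost surely
it occurs at only finitely many net points. By (\ref{EqUpper}), it follows that
$|f|+|f'|\ge q^{-L}e^{\phi}$ throughout the annulus for all large $q$. This
proves (\ref{EqEven}).

By Theorem~\ref{ThmEven}, almost surely $f$ satisfies (A) and (B), and
$e^{i\theta}f$ satisfies the measurable condition (C) for almost every $\theta$.
By Fubini's theorem, there is a $\theta$ for which $e^{i\theta}f$ satisfies (C)
almost surely. But $e^{i\theta}f$ and $f$ have the same distribution. So
Theorem~\ref{ThmStrong} applies to $f$ almost surely.
\end{proof}

\section{Landing of Dynamic Rays}\label{SecLanding}

From now on, $g$ is an exponential sum with only simple zeros, whose
frequencies satisfy $|b_j|=1$ and contain $0$ in the interior of their convex
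hull. An example is
\[
\cos z+\cosh z=2\cos\left(\tfrac{1+i}2z\right)\cos\left(\tfrac{1-i}2z\right).
\]
We keep the notation of Section~\ref{SecSums}. No three frequencies are
collinear, and there is a $c_0\in(0,1)$ with $\max_j\Re(b_jz)\ge c_0|z|$ for all
$z$. So $h\ge c_0|z|-C$, and by (E1):
\begin{equation}\label{EqSublevel}
\parbox{0.8\textwidth}{\emph{for every $M$, the curves in $\{|g|\le M\}$ have
bounded diameter.}}
\end{equation}

Let $f:=\lambda g$, and let $E$ be the set from the proof of
Theorem~\ref{ThmSums}. Call $\lambda$ \emph{good} if $f^l(\zeta)\notin E$ for
every critical point $\zeta$ and every $l\ge1$. That proof shows that
$|g(\zeta)|\ge ce^{c|\zeta|}$ at all but finitely many critical points, and no
critical value is $0$. So $\sum|g(\zeta)|^{-1/2}$ converges when taken over all
critical points. Also $|g(z)|>R_0$ for all large $z\notin E$. Summing
(\ref{EqFail}) therefore shows:

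\smallskip\noindent
\emph{The parameters which are not good occupy a proportion $O(r^{-1/2})$ of the
annulus $r\le|\lambda|\le2r$.}

\smallskip\noindent
In what follows, $\lambda$ is good and $|\lambda|$ is large. Then all
postcritical points are large and regular. Constants depend only on $g$.

Call a curve $\gamma\colon[0,\infty)\to\C$ \emph{straight} if it tends to
$\infty$ and there is an index $j$ such that for all $s\le s'$,
\begin{gather*}
\Re(b_j\gamma(s))\ge c_0|\gamma(s)|-C_0,\\
\Re\big(b_j(\gamma(s')-\gamma(s))\big)\ge-C_0,\qquad
\big|\Im\big(b_j(\gamma(s')-\gamma(s))\big)\big|\le C_0\,.
\end{gather*}
The constant $C_0$ is chosen in the next lemma. Let $\Omega_j'\subset\Omega_j$ be
defined like $\Omega_j$, with $A+12$ in place of $A$.

\begin{lemma}[Lifts of Straight Curves]\label{LemStraight}
There is a $C_0$ such that the following holds for large $|\lambda|$. If
$f\circ\gamma$ is straight, then $\gamma$ is straight, say with index $j$, and it
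lies in $\Omega_j$ except for an initial arc of diameter at most $C_0$. If
$\gamma(0)\in\Omega_k'$ and $|\gamma(0)|\ge C_0$, then $k=j$ and all of $\gamma$
lies in $\Omega_j$.
\end{lemma}

\begin{proof}
Fix a large $R$ depending only on $g$. Suppose first that $g\circ\gamma$ is
$2$-radial with modulus at least $R$, and that $\gamma$ tends to $\infty$.

Assume that $\gamma(s_0)\in\Omega_j'$. By (E2), while $\gamma$ remains in
$\ovl\Omega_j$, the number $b_j(\gamma(s)-\gamma(s_0))$ has real part at least
$-4$ and imaginary part in $[-4,4]$. This half-strip lies in $\Omega_j$, because
$\Re((b_j-b_k)\ovl b_j)>0$ and $|b_j-b_k|\le2$. So $\gamma$ stays in $\Omega_j$
after time $s_0$, and by (E2) it satisfies the three inequalities from then on
with a constant depending only on $g$.

We show next that a compact initial arc which avoids all $\Omega_j'$ has
bounded diameter. Once the arc has diameter more than $2$, (E1) and the
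$2$-radial property give $|g|\ge ce^h$ at all later points. We consider only
this later part. By (E4), there is a fixed pair $j,k$ such that along the arc,
the affine function $\omega:=\log T_j-\log T_k$ has bounded real part, while all
other terms are $o(e^h)$ as $R\to\infty$. In particular $1+e^{-\omega}$ is
bounded away from $0$. Since $|b_j|=|b_k|$, the number $b_j/(b_j-b_k)$ has real
part $1/2$. Hence on any subarc with $\Re\omega\ge0$,
\[
\arg g=\tfrac12\Im\omega+\kappa\Re\omega+\Arg(1+e^{-\omega})+\text{const}+o(1),
\]
where $\kappa$ is a real constant and $|\Arg(1+e^{-\omega})|\le\pi/2$. So such a
subarc has bounded diameter.

At a point with $\omega=iy$ and $|y-2\pi l|<\pi$, where $l\in\Z$, the right side
equals $\pi l+\text{const}+o(1)$. The argument of $g$ varies by at most $2<\pi$.
So if both ends of the subarc lie on the line $\Re\omega=0$, they have the same
value of $l$. By symmetry, the same conclusions hold for subarcs with
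$\Re\omega\le0$. Since $l$ is locally constant on the compact set of times at
which $\Re\omega=0$, it is constant on that set. Thus the arc meets this line
only in one segment of length $2\pi$, and its diameter is bounded.

Now let $f\circ\gamma$ be straight. Let $s_1$ be the first time at which
$|f\circ\gamma|\ge2R|\lambda|$. By (\ref{EqSublevel}), $\gamma([0,s_1])$ has
bounded diameter. If $|\lambda|$ is large in terms of $C_0$, then after time
$s_1$ the modulus of $f\circ\gamma$ can decrease by at most $2C_0$, and its
argument varies by at most $\pi/2+o(1)<2$. So the first part of the proof
applies to $\gamma|_{[s_1,\infty)}$. All the bounds obtained depend only on $g$,
and we choose $C_0$ to exceed them. For the last statement, note that $s_1=0$
if $\gamma(0)\in\Omega_k'$ is large.
\end{proof}

Fix a large constant $R_*$, assume that $|\lambda|\ge R_*$, and put
$B_*(w):=D(w,\max\{|w|,R_*\}/2)$.

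\begin{lemma}[Shrinking Everywhere]\label{LemShrinkAll}
There is a $\theta<1$ such that for every $x\in\C$ and every $m$, the component
of $f^{-m}(B_*(x_m))$ containing $x$ has diameter at most
$C\theta^m\max\{|x|,R_*\}$.
\end{lemma}

\begin{proof}
Let $R$ be as in Lemma~\ref{LemSumsB} for $K=2$. The disk $B_*(w)/\lambda$ either
equals some $B(w')$ with $|w'|\ge2R$, or is contained in $D(0,3R)$. By
Lemma~\ref{LemSumsB} and (\ref{EqSublevel}), all components of $f^{-1}(B_*(w))$
have diameter at most some $D$ which does not depend on $R_*$. By (E1), $f$ has
bounded degree on them. We take $R_*\ge8D$.

Now repeat the proof of Lemma~\ref{LemShrink} with $B_*$ in place of $B$ and
$\Delta_j=\ovl D(x_j,D)$. All postcritical points are regular and have modulus
greater than $2R_*$. So by (\ref{EqRegular}), at most one of the domains
$P_j^k$, $0\le j<k$, contains critical points. The degrees of the maps
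$P_0^k\to B_*(x_k)$ are therefore bounded, and so the moduli of the annuli are
bounded below.
\end{proof}

A \emph{tail} is a curve $\gamma$ such that $f^k\circ\gamma$ is straight for every
$k\ge0$. Images and terminal parts of tails are tails.

\begin{lemma}[Existence of Tails]\label{LemTails}
Every $x\in\C$ is the initial point of a tail. Every sequence of tails with
bounded initial points has a subsequence which converges to a tail.
\end{lemma}

\begin{proof}
Let $\beta^n$ be curves with bounded initial points such that $f^k\circ\beta^n$
is straight for $k\le n$. Stop $\beta^n$ when it first reaches modulus $M$; the
rest of the curve has small spherical diameter if $M$ is large. For $n\ge m$,
the image of the stopped curve under $f^m$ can be cut into at most $N(M,m)$
arcs of diameter at most $2C_0+1<R_*/2$. To do so, cut it whenever $\Re(b_jz)$
first reaches a new integer. By Lemmas~\ref{LemShrinkAll}
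and~\ref{LemCompact}, a subsequence of the $\beta^n$ converges to a curve
which tends to $\infty$. The defining inequalities pass to the limit, and by
(\ref{EqSublevel}) all images of the limit curve are unbounded. So the limit is
a tail. This proves the second claim.

For the first, choose $j$ to maximize $\Re(b_jx_n)$. The half-line
$x_n+\ovl b_j[0,\infty)$ is straight. Lifting it back to $x$ gives a curve
$\beta^n$ as above, by (\ref{EqSublevel}) and Lemma~\ref{LemStraight}.
\end{proof}

\begin{lemma}[Head Start]\label{LemHead}
Let $\gamma$ be a tail which is not constant on $[s,s']$, and put $p=\gamma(s)$
and $q=\gamma(s')$. Then $q\in I(f)$, and $\log^+|p_k|/\log|q_k|\to0$. If $j$ is
the index of $f^k\circ\gamma$, then for large $k$
\begin{equation}\label{EqParabola}
\Re(b_jq_k)>0\qquad\text{and}\qquad|\Im(b_jq_k)|\le|q_k|^{o(1)}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{LemShrinkAll}, the arc $f^k(\gamma([s,s']))$ has diameter at least
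$R_*/2$ for all large $k$. By straightness,
$d_k:=\Re(b_j(q_k-p_k))\ge R_*/2-3C_0$. By Lemma~\ref{LemStraight}, $q_k$ lies in
$\Omega_j$, and $p_k$ is within distance $C_0$ of $\Omega_j$. Hence
\[
|q_{k+1}|\ge c|\lambda|e^{\Re(b_jq_k)},\qquad
|p_{k+1}|\le C|\lambda|e^{\Re(b_jp_k)}\,,
\]
with constants independent of $R_*$. The first inequality gives
$|q_{k+1}|\ge c|\lambda|e^{c_0|q_k|}$, so $q$ escapes. Together they give
$|q_{k+1}|\ge ce^{d_k}|p_{k+1}|\ge4|p_{k+1}|$, as $R_*$ is large. Therefore
$d_{k+1}\ge|q_{k+1}|/2\to\infty$, and so $|p_k|/|q_k|\to0$. It follows that
\[
\log^+|p_{k+1}|\le|p_k|+O(1)=o(|q_k|)=o(\log|q_{k+1}|)\,.
\]
Finally, $|\Im(b_jq_k)|\le|p_k|+C_0$, which gives (\ref{EqParabola}).
\end{proof}

In particular $p_k\ne q_k$ for all $k$. So after collapsing intervals of
constancy, every tail is injective, and every iterate of $f$ is injective onit. Let $\Rays\subset I(f)$ be the set of all non-initial points of tails. Then
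$f(\Rays)\subset\Rays$. By (\ref{EqParabola}), every orbit in $\Rays$ eventually
stays in $E$. Since $\lambda$ is good, $\Rays$ contains no critical point.

\begin{lemma}[Tails Do Not Branch]\label{LemNested}
If two tails have a common point $q\in\Rays$, then one contains the other.
\end{lemma}

\begin{proof}
By shortening the tails slightly and taking closures afterwards, we may assume
that their initial points $p$ and $p'$ are in $\Rays$. Let $S_k$ and $S_k'$ be
their images under $f^k$. By (\ref{EqParabola}) and Lemma~\ref{LemStraight},
there is an $m$ such that for each $k\ge m$, the connected set $S_k\cup S_k'$
lies in $\Omega_j\cap\{\Re(b_jz)\ge4\}$ for some $j=j(k)$, which is the index of
both curves.

Let $y\in S_k$ and $y'\in S_k'$. The branch $\Psi$ of $\log f$ on the convex set
$\Omega_j$ satisfies $|y-y'|\le2|\Psi(y)-\Psi(y')|$, by (E2). On $S_k\cup S_k'$ we
have $\Psi=\log\circ f$ for one branch of $\log$ on the half-plane containing
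$S_{k+1}\cup S_{k+1}'$, and this branch has derivative at most $1/4$. Hence
\[
|y-y'|\le|f(y)-f(y')|/2\,.
\]

By symmetry, assume that $\Re(b_jp_k)\le\Re(b_jp_k')$ for infinitely many $k$. For
these $k$, straightness shows that every point of $S_k'$ is within $4C_0$ of
$S_k$. So every point of $S_m'$ is within $2^{m-k}\cdot4C_0$ of the closed set
$S_m$, and therefore $S_m'\subset S_m$. The two tails are lifts of these arcs
under $f^m$ through the common point $q$, and $f^m$ is locally injective at all
their points. By uniqueness of lifts, they are nested as well.
\end{proof}

A \emph{dynamic ray} is a maximal tail with its initial point removed. It
\emph{lands} at that initial point.

\begin{theorem}[The Plane Consists of Rays and Landing Points]\label{ThmLanding}
Let $g$ be as in this section, and let $\lambda$ be good and sufficiently large.
Then the Julia set of $f=\lambda g$ is $\C$. The set $\Rays$ is the disjoint
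union of the dynamic rays, and each of them lands in $\C\sm\Rays$. Every point
of $\C\sm\Rays$ is the landing point of at least one ray.
\end{theorem}

\begin{proof}
Let $q\in\Rays$. The tails through $q$ are nested, and by straightness their
initial points are bounded. Their union is the union of an increasing sequence
of them, so by Lemma~\ref{LemTails} its closure is a tail. This is the unique
maximal tail through $q$. If its initial point were in $\Rays$, then that point
would be a non-initial point of another tail, which would be strictly larger by
Lemma~\ref{LemNested}. So $q$ lies on exactly one ray, and this ray lands in
$\C\sm\Rays$.

Every $x\notin\Rays$ is the initial point of a tail, by Lemma~\ref{LemTails}. No
larger tail can contain $x$ as a non-initial point, so this tail is maximal.

Finally, suppose that a disk lies in the Fatou set. It contains two points
$p,q$ as in Lemma~\ref{LemHead}, on a tail starting at its center. Since $q$
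escapes, $f^k\to\infty$ locally uniformly on the disk. Harnack's inequality for
$\log|f^k|$ then bounds $\log|q_k|/\log|p_k|$, contradicting
Lemma~\ref{LemHead}.
\end{proof}

\section{Dynamics and Dimension}

\begin{theorem}[The Rays Have Dimension One]\label{ThmDimension}
In Theorem~\ref{ThmLanding}, the set $\Rays$ has Hausdorff dimension $1$.
\end{theorem}

\begin{proof}
The set $\Rays$ contains curves, so only the upper bound needs proof. Fix
$\eps\in(0,1/2)$ and a large $M$. Let $\Pi$ be the set of $z$ with $|z|\ge M$
such that $\Re(b_jz)>0$ and $|\Im(b_jz)|\le|z|^\eps$ for some $j$. Let $Y$ be the
set of points whose orbits stay in $\Pi$. By (\ref{EqParabola}), we have
$\Rays\subset\bigcup_kf^{-k}(Y)$, so it suffices to show that
$\dim Y\le s:=1+2\eps$.

Tile the plane by squares of side $1/10$, and keep those which meet $\Pi$. Each
such square $Q$ lies in some $\Omega_j$. By (E2), $|f|$ is comparable on $Q$ to a
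number $r(Q)$, which is large when $M$ is large, and
$|f(z)-f(z')|\ge c\,r(Q)|z-z'|$ on $Q$. The image $f(Q)$ meets at most
$Cr(Q)^{1+\eps}$ of our squares. The points with $f^k(z)\in Q_k$ for
$0\le k\le m$ form a set of diameter at most $\prod_{k<m}C/r(Q_k)$. For fixed
$Q_0$, the $s$-th powers of these diameters add up to at most
\[
\Big(\sup\nolimits_QC\,r(Q)^{1+\eps-s}\Big)^m\le2^{-m}
\]
if $M$ is large. So $Y\cap Q_0$ has $s$-dimensional measure zero.
\end{proof}

\noindent
{\sc A dimension paradox.}
For most large $\lambda$, the map $\lambda(\cos z+\cosh z)$ thus divides the plane
into a set $\Rays$ of dimension $1$, made of disjoint curves, and a set of full
measure which consists only of their endpoints. This is the picture found in
\cite{Schleicher} for cosine maps with finite postcritical set. Here it occurs
for a set of parameters of positive measure, for maps whose critical values are
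unbounded.

\medskip\noindent
{\sc Remark on possible extensions.}
Three questions are left open. First, we do not know whether the strong form of
Eremenko's conjecture holds for every exponential sum. By
Theorem~\ref{ThmSums}, a counterexample would have to be a point for which
$\log\log|x_k|$ grows at most linearly. Second, we have not determined the
dimension of the curves of $F_\rho$. Its critical points are spread over the
whole plane, so we have no analogue of Lemma~\ref{LemStraight}. Third, our
method says nothing about functions such as $z+a+b\sin z$, which stay within
bounded distance of the identity on a strip and violate (B).

\end{document}
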